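\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\rmH}{\mathrm{H}}
\newcommand{\Int}{\mathrm{int}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\Skalg}{\mathrm{SkAlg}}
\newcommand{\Skcat}{\mathrm{SkCat}}
\newcommand{\SSk}{\mathcal{S}\mathrm{k}}
\newcommand{\SSkalg}{\mathcal{S}\mathrm{kAlg}}
\newcommand{\SSkcat}{\mathcal{S}\mathrm{kCat}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
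\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\hgt}{ht}

\title{Derived skein modules have finite length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a connected reductive group and let $q$ be any parameter that is not a root of unity. We prove that the homology of the derived $G$-skein module of a compact connected oriented 3-manifold with nonempty boundary is bounded and has finite length over the skein category of the boundary. For closed manifolds this extends Bai's derived finiteness theorems from generic $q$ to every such $q$, with a polynomial dimension bound and a rational Poincar\'e series. For thickened surfaces it proves the compact generation conjecture of Gunningham--Jordan--Vazirani, in both its ordinary and its derived form. We also obtain, for every $G$, the holonomicity and the Bernstein inequality conjectured by Jordan--Romaidis for $\SL_2$ and $\GL_2$.
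\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Finiteness of skein modules}

The skein module $\Sk_G(M)$ of an oriented 3-manifold is spanned by ribbon graphs colored by representations of a quantum group, modulo the relations that hold in a ball. Witten asked whether it is finite-dimensional when $M$ is closed and $q$ is generic. Gunningham, Jordan and Safronov \cite{GJS} treated this question for reductive $G$ by writing $\Sk_G(M)$ as a tensor product of internal skein modules and applying deformation quantization.

Bai \cite{Bai} gave axioms for a chain complex $\SSk_G(M)$, the derived skein module, whose zeroth homology is $\Sk_G(M)$. The main finiteness theorems of that paper \cite[Theorems 5.12 and 5.14]{Bai} concern closed $M$ and generic $q$. They state that the internal derived skein module $\SSk^\Int_G(M-\mathbb B)$ of the complement of a ball has finite-dimensional total homology, and that $\SSk_G(M)$ has finite-dimensional homology in each degree.

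More is known for small groups. Jordan and Romaidis \cite{JR} allow boundary. For $G=\mathbb G_m,\SL_2,\GL_2$ and generic $q$, they prove that the internal skein module is finitely generated and holonomic, and they observe that their argument extends to derived tensor products. Belletti and Detcherry \cite{BD} gave a constructive proof of finiteness for $\SL_2$. Most recently, Belletti \cite{Bel} proved that $\Sk_{\SL_2}(M)$ is finite-dimensional for closed $M$ whenever $q$ is not a root of unity, with an explicit bound. He also announced a paper on finiteness in higher rank.

\subsection{Why go beyond generic parameters and closed manifolds?}

Deformation quantization works in the $\hbar$-adic completion at $q=1$, so it does not reach a value such as $q=2$. Yet the formulas of \cite{Bai} hold at all non-roots of unity, and one expects finiteness there too. Manifolds with boundary matter because they control skein categories. Two conjectures record these expectations.

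\begin{conj}\label{JRconj}
(\cite[Conjectures 1 and 2]{JR}) Let $G=\SL_2$ or $\GL_2$, and let $q$ not be a root of unity. Skein modules are finitely generated over the skein algebra of the boundary, and internal skein modules are holonomic. Every simple strongly equivariant $\mathcal D_q(G)$-module has Gelfand--Kirillov dimension at least $\dim G$.
\end{conj}

\begin{conj}\label{GJVconj}
(\cite{GJV}; derived form in \cite[\S6.2]{Bai}) For reductive $G$, generic $q$ and a closed surface $\Sigma$, the category of modules over the skein category of $\Sigma$ has a compact projective generator. The free cocompletion of the derived skein category has a compact generator.
\end{conj}

Conjecture \ref{GJVconj} was proved in \cite{GJV} for $\Sigma=T^2$ and $G=\GL_N,\SL_N$. A proof for $\SL_2$ in every genus, by Detcherry and Jordan, is announced there.

\subsection{This paper: growth in every homological degree}

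Let $G$ be any connected reductive group, and let $q$ not be a root of unity. We prove the following.

\begin{itemize}
\item \textbf{Derived holonomicity.} (Theorems \ref{main} and \ref{boundary}) Let $M$ be compact and connected with $\partial M\ne\emptyset$. The homology of the relative derived skein module of $M$ is bounded and has finite length over $\Skcat_G(\partial M)$. In particular $\bigoplus_i\rmH_i\SSk_G(M)$ has finite length over $\Skalg_G(\partial M)$.

\item \textbf{Derived finiteness at every non-root of unity.} (Theorem \ref{closed}) Let $M$ be closed, with a Heegaard splitting of genus $g$ and complexity $\ell$ (Definition \ref{presentation}). The homology of $\SSk^\Int_G(M-\mathbb B)$ lies in degrees $0,\dots,g\dim G$, and its total dimension is at most $C\ell^{\,g\dim G}$ with $C=C(G,q,g)$. The Poincar\'e series of $\SSk_G(M)$ is a polynomial times that of $BG$.

\item \textbf{Compact generation.} (Theorem \ref{generator}) Conjecture \ref{GJVconj} holds, and $q$ need not be generic.

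\item \textbf{Bernstein inequality.} (Theorem \ref{bernstein}) Every nonzero equivariant module over the internal skein algebra of genus $g$ has Gelfand--Kirillov dimension at least $g\dim G$. Together with Theorem \ref{boundary}, this proves Conjecture \ref{JRconj} for all $G$, where holonomic means finitely generated of the least possible Gelfand--Kirillov dimension.
\end{itemize}

The existence of a derived skein theory for quantum groups is an assumption in \cite[Remark 3.6]{Bai}. Our statements about $\SSk$ and $\SSkcat$ hold for any theory satisfying Bai's axioms. Our statements about ordinary skein modules and categories, and about the explicit complexes $K(M)$ of Definition \ref{presentation}, are unconditional.

The central step is Theorem \ref{drop}: attaching a 2-handle lowers the growth exponent of a module by $\dim G$ \emph{in every homological degree}. The loop dual to the attaching curve turns one homology class into $\dim T$ independent classes, for any representation $T$. We construct representations $T_n$ of dimension at least $n^{\dim G}$ that have free resolutions of bounded rank and of degree $O(n)$. These resolutions force all the new classes into a bounded number of copies of one filtered piece of the module.

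Several ingredients are due to others. Treating one 2-handle at a time is the strategy of \cite{JR}. In degree zero, and for $\SL_2$, Belletti \cite{Bel} bounds the dimension by a count of the same kind. Steps 1 and 2 of Lemma \ref{simple} are a higher-rank internal form of his vacuum operators. Theorem \ref{bernstein} follows Joseph's proof of Bernstein's inequality and Bernstein's proof of finite length for the Weyl algebra; see \cite[Chapters 9--10]{Cou} and the general formulation in \cite{Bav}. The description of a tensor product of opposite Verma modules used in Proposition \ref{test} is Lusztig's \cite[Chapter 23]{Lus}. The analogue of Theorem \ref{generator} for $\mathcal D$-modules is in \cite{BGR}.

\subsection{Outlook}

We do not prove that the dimensions are independent of $q$, and we do not identify a smallest compact generator. Our constants are not explicit. For $\SL_2$ in degree zero, the bound of \cite{Bel} is explicit and has a smaller exponent than ours.

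\subsection{Notations}

\begin{itemize}
\item $G$ is split connected reductive, with character lattice $\Lambda$ of rank $r$, dominant weights $\Lambda^+$, Weyl group $W$ and $N$ positive roots. We put $D=\dim G=2N+r$.
\item $(\,,):\Lambda\times\Lambda\to\frac1d\mathbb Z$ is the nondegenerate invariant form defining the quantum group. We also fix a $W$-invariant Euclidean norm $|\cdot|$ and a basis $\eta_1,\dots,\eta_r$ of $\Lambda$.
\item Either $\kk=\mathbb Q(q^{1/d})$, or $\kk=\mathbb C$ and $q^{1/d}\in\mathbb C^\times$ is not a root of unity.
\item $\CA=\mathrm{Rep}^{\mathrm{fd}}_q(G)$ is the semisimple ribbon category with simple objects $V_\lambda$, $\lambda\in\Lambda^+$. The objects of $\CC$ are arbitrary direct sums of these. We drop the subscript $G$ from now on.
\item A \emph{filtration} of $L$ is an exhaustive chain of finite-dimensional subspaces $L_{\le0}\subset L_{\le1}\subset\cdots$. Filtrations of modules are compatible with the filtration of the algebra.
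\item $C$ denotes a positive integer that may change from line to line. It depends only on $G$, $q$ and the genus $g$. Estimates are asserted for all $n\ge1$.
\end{itemize}

\subsection{Outline}

Section \ref{algebra} constructs the resolutions of bounded rank. Section \ref{skeins} recalls internal skein algebras and describes handle attachment. Section \ref{holonomic} proves the lower and upper growth estimates. Section \ref{finiteness} deduces the finiteness theorems.

\section{Algebraic setting}\label{algebra}

\subsection{Quantum groups}

Let $U$ be the quantum group, with generators $E_i,F_i,K_\lambda$ $(\lambda\in\Lambda)$, antipode $S$ and coproduct
\[
\Delta E_i=E_i\otimes1+K_i\otimes E_i,\qquad \Delta F_i=F_i\otimes K_i^{-1}+1\otimes F_i,\qquad K_i=K_{\alpha_i}.
\]
It has the triangular decomposition $U=U^+\otimes U^-\otimes U^0$, with $U^\pm$ graded by word length. Let $U_{\le n}$ be the span of the words of length at most $n$ in $E_i,F_i,K_{\pm\eta_j}$. By the commutation relations, $U_{\le n}$ lies in the span of the elements $u^+u^-K_\lambda$ with $\deg u^++\deg u^-\le n$ and $|\lambda|\le Cn$. Also $S^{\pm1}(U_{\le n})\subset U_{\le Cn}$.

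Let $Z(\mu)$ be the Verma module of highest weight $\mu$, and write $w\cdot\mu=w(\mu+\rho)-\rho$.

\begin{thm}\label{BGG}
(\cite{HK}) For $\mu\in\Lambda^+$, the module $V_\mu$ has a resolution whose $j$-th term is the sum of the modules $Z(w\cdot\mu)$ over the elements $w\in W$ of length $j$.
\end{thm}

The differentials preserve the $\Lambda$-grading, so the semisimple case gives the reductive one. Twisting by the Chevalley involution, the simple module $V^-_\lambda$ of lowest weight $-\lambda$ is resolved in the same way by the Verma modules $Z^-(w\cdot\lambda)$ of lowest weight $-(w\cdot\lambda)$.

\subsection{The reflection equation algebra}

Let $\OO=\bigoplus_\lambda V_\lambda^*\otimes V_\lambda$ be the reflection equation algebra, an augmented algebra in $\CC$. The summands with $|\lambda|\le n$ define an algebra filtration $\OO_{\le n}$. By Weyl's dimension formula,
\begin{equation}\label{dimO}
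C^{-1}n^D\le\dim\OO_{\le n}\le Cn^D .
\end{equation}
For $X\in\CA$, let $\sA_X\in\End(X)\otimes\OO$ be the matrix of coefficients of $X$. It is invertible. If $L$ is an $\OO$-module in $\CC$, then $\sA_X$ acts $U$-linearly on $X\otimes L$.

Let $R$ be the universal $R$-matrix, with $(\Delta\otimes\id)R=R_{13}R_{23}$ and $(\id\otimes\Delta)R=R_{13}R_{12}$.

\begin{thm}\label{JL}
(\cite{JL,Cal}; see \cite[Chapter 3]{VY}) Sending $\sA_X$ to the image of $R_{21}R_{12}$ in $\End(X)\otimes U$ defines an injective homomorphism of augmented algebras $\OO\to U$. It is equivariant for the left adjoint action, and its image is $\bigoplus_{\lambda\in\Lambda^+}\ad(U)K_{-2\lambda}$. Each summand of $\OO$ maps onto one summand of the image.
\end{thm}

The references treat simply connected semisimple groups, and the statement is immediate for tori. In general, cover $G$ by a product of two such groups and keep the summands with $\lambda\in\Lambda^+$.

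We regard $\OO$ as a subalgebra of $U$. The two identities for $R$ give
\begin{equation}\label{coproduct}
(\id\otimes\Delta)\sA_X=R_{21}(\sA_X)_{13}R_{12},\qquad\text{hence}\qquad\Delta(\OO_{\le n})\subset U\otimes\OO_{\le n}.
\end{equation}
If $|\lambda|\le n$, then the weights of $V_\lambda$ have norm at most $n$, and homogeneous elements of $U^\pm$ of degree greater than $Cn$ act on $V_\lambda$ by zero. The form of $R$ therefore gives
\begin{equation}\label{OinU}
\OO_{\le n}\subset U_{\le Cn}.
\end{equation}

\begin{lem}\label{flat}
$U$ is flat as a right $\OO$-module. For every filtered left $\OO$-module $L$, the image of $U_{\le n}\otimes L_{\le n}$ in $U\otimes_\OO L$ has dimension at most $2^r\dim L_{\le Cn}$.
\end{lem}
\begin{proof}
Grade $U$ by $\Lambda/2\Lambda$, giving $E_i,F_i,K_\nu$ the degrees $0,\alpha_i,\nu$. The part $U'$ of degree zero is generated by $E_i$, $F_iK_i$ and the $K_{2\lambda}$. We have $U=\bigoplus_\nu K_\nu U'$, where $\nu$ runs through $2^r$ coset representatives, one of which is $0$. The formulas
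\[
\ad(E_i)y=E_iy-K_iyK_i^{-1}E_i,\qquad \ad(F_i)y=(F_iy-yF_i)K_i
\]
show that $\OO\subset U'$.

Put $s=K_{-4\rho}\in\OO$. Conjugation by $s$ preserves each $\OO_{\le n}$, so $\bigcup_ms^{-m}\OO$ is a subalgebra of $U'$. It contains $E_i$ and $F_iK_i$, because $\ad(E_i)s$ and $\ad(F_i)s$ are nonzero multiples of $E_is$ and $F_iK_is$. It contains every $K_{-2\lambda}$, because $\lambda+2m\rho$ is dominant for large $m$. So it equals $U'$. Thus $U$ is the increasing union of the free right modules $\bigoplus_\nu K_\nu s^{-m}\OO$, and is flat.

Choose $m$ and $c$ such that $U_{\le1}K_\nu\subset\sum_{\nu'}K_{\nu'}s^{-m}\OO_{\le c}$ for all representatives $\nu$. By induction, $U_{\le n}\subset\sum_\nu K_\nu s^{-mn}\OO_{\le cn}$. The image in question therefore lies in $\sum_\nu K_\nu s^{-mn}\otimes L_{\le(c+1)n}$.
\end{proof}

\subsection{Resolutions of bounded rank}

\begin{prop}\label{test}
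There are modules $T_n\in\CA$ $(n\ge1)$ and free $U$-resolutions $Q_{n,\bullet}\to T_n$ with the following properties.
\begin{enumerate}
\item $\dim T_n\ge n^D$, and the highest weights of $T_n$ have norm at most $Cn$.
\item $Q_{n,i}=U^{b_i}$, where $b_i$ does not depend on $n$.
\item Put $Q_{n,-1}=T_n$, placed in filtration degree $0$. For every $i\ge-1$ and every $c$ there is $c'$ such that, for all $n$, each cycle in $(Q_{n,i})_{\le cn}$ is the boundary of an element of $(Q_{n,i+1})_{\le c'n}$.
\end{enumerate}
Moreover, the trivial $U$-module has projective dimension at most $D$.
\end{prop}
\begin{proof}
Choose $\omega_1,\dots,\omega_r\in\Lambda$ such that $(\eta_j,\omega_l)\ne0$ exactly when $j=l$. Put
\[
\lambda_n=2mn\rho,\qquad \Pi_n=\Big\{\lambda_n+\sum_jt_j\omega_j:\ t_j\in\mathbb Z,\ 0\le t_j<n\Big\},\qquad T_n=\bigoplus_{\mu\in\Pi_n}V^-_{\lambda_n}\otimes V_\mu .
\]
Here the integer $m\ge1$ is fixed so that $\langle\mu,\alpha_i^\vee\rangle\ge n$ for all $i$, all $n$ and all $\mu\in\Pi_n$. There are $n^r$ summands, and each tensor factor has dimension at least $n^N$. This proves (1).

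For a sequence $(X_n)$ of filtered spaces, let $X^\flat$ be the space of sequences $(x_n)$ such that, for some $c$, we have $x_n\in(X_n)_{\le cn}$ for all $n$. The constant sequence $U$ gives a ring $U^\flat$, and a sequence of filtered $U$-modules gives a $U^\flat$-module. In particular $T^\flat=\prod_nT_n$ is one. We show that $T^\flat$ is of type $FP_\infty$, meaning that it has a resolution by finitely generated free $U^\flat$-modules.

\emph{Step 1: induced modules.} For $\zeta\in\Lambda$ let $I(\zeta)=U\otimes_{U^0}\kk_\zeta$, filtered by total degree in $U^+\otimes U^-$. Let $\xi$ and $v$ be the generators of $Z^-(\lambda')$ and $Z(\mu')$. Say that $u^+\xi\otimes u^-v$ has depth $\deg u^++\deg u^-$. The coproduct formulas give
\[
u^+u^-(\xi\otimes v)=u^+\xi\otimes u^-v+(\text{terms of smaller depth}).
\]
Hence $I(\mu'-\lambda')\cong Z^-(\lambda')\otimes Z(\mu')$, and the filtration corresponds to the filtration by depth.

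\emph{Step 2: the double BGG resolution.} Tensor the resolutions of $V^-_{\lambda_n}$ and $V_\mu$ from Theorem \ref{BGG}, and sum over $\mu$. We get a resolution of $T_n$ of length $2N$. Its terms are sums of the modules
\[
Y_n^{w,w'}=\bigoplus_{\mu\in\Pi_n}I(w'\cdot\mu-w\cdot\lambda_n),\qquad w,w'\in W,
\]
each occurring once. In the summand indexed by $\mu$, give a tensor product of vectors of weights $\nu$ and $\nu'$ the degree
\[
\delta=\hgt(\nu+\lambda_n)+\hgt(\mu-\nu').
\]
The differentials preserve $\delta$, so the augmented complex is exact in each degree $\delta$. On $T_n$ we have $\delta\le Cn$. On $Y_n^{w,w'}$, the degree $\delta$ differs from the depth by at most $Cn$. So the complex stays exact when we apply $\flat$.

\emph{Step 3: the Cartan part.} Fix $w,w'$ and put $z_j=K_{w'\eta_j}$, so that $U^0=\kk[z_1^{\pm1},\dots,z_r^{\pm1}]$. The weights $w'\cdot\mu-w\cdot\lambda_n$ have the form $\zeta_n+\sum_jt_jw'\omega_j$. On such a weight, $z_j$ takes the value $q^{(w'\eta_j,\zeta_n)+t_j(\eta_j,\omega_j)}$. These $n$ values are distinct, since $q$ is not a root of unity. Let $f_j\in\kk[z_j]$ be the monic polynomial having them as roots. By the Chinese remainder theorem,
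\[
Y_n^{w,w'}=U\otimes_{U^0}U^0/(f_1,\dots,f_r).
\]
The Koszul complex of $f_1,\dots,f_r$ resolves this module by the free modules $U^{\binom ri}$. Its differentials have entries in $U_{\le Cn}$.

A Laurent polynomial $p(z_j)$ with exponents in $[-a,a]$ is uniquely of the form $f_jp'+p''$ with the exponents of $p''$ in $[0,n)$. The exponents of $p'$ then lie in $[-a,a]$. These division maps give a $\kk$-linear contraction of the augmented Koszul complex over $U^0$. Tensor it with $U^+\otimes U^-$. The resulting contraction sends elements of degree at most $a$ to elements of degree at most $C(a+n)$. So the Koszul resolution also stays exact under $\flat$, and $(Y^{w,w'})^\flat$ is of type $FP_\infty$.

\emph{Step 4: conclusion.} The cokernel of an injection between modules of type $FP_\infty$ is of type $FP_\infty$, by the mapping cone construction. Steps 2 and 3 therefore give a resolution of $T^\flat$ by modules $(U^\flat)^{b_i}$. Multiply it by the central idempotent of $U^\flat$ supported at the index $n$. This gives a resolution $Q_{n,\bullet}$ of $T_n$ satisfying (2).

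Fix $i$ and $c$. The cycles in $(Q_{n,i})_{\le cn}$ form a finite-dimensional space. We can therefore choose among them a cycle $x_n$ for which the least degree of a preimage is as large as possible. The sequence $(x_n)$ is a cycle in the augmented resolution of $T^\flat$, so it is a boundary. This proves (3).

Finally, each $I(\zeta)$ has a Koszul resolution of length $r$. The module $\kk=V_0^-\otimes V_0$ has a resolution of length $2N$ by sums of modules $I(\zeta)$, so its projective dimension is at most $2N+r$.
\end{proof}

\section{Derived skein theory}\label{skeins}

\subsection{Skeins of punctured surfaces}

Present the surface $\Sigma_g^\circ$ of genus $g$ with one boundary circle as a disk with $2g$ bands in standard position. Fix an interval $J$ of $\partial\Sigma_g^\circ$ on the disk, called the \emph{gate}. The cores of the bands give loops $a_1,b_1,\dots,a_g,b_g$ based at $J$.

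Let $A_g=\Skalg^\Int(\Sigma_g^\circ)$, an algebra in $\CC$. Morphisms $V\to A_g$ are skeins in $\Sigma_g^\circ\times I$ that end on the wall $J\times I$ with label $V$. Multiplication is stacking, and a tangle in a collar of the wall acts by precomposition. We use the following description from \cite[\S\S5--6]{BZBJ} and \cite[\S2]{GJS}.

\begin{enumerate}
\item[(A1)] $A_g=\bigoplus A(\vec\lambda)$ over $\vec\lambda\in(\Lambda^+)^{2g}$, with $A(\vec\lambda)\cong\bigotimes_jV_{\lambda_j}^*\otimes V_{\lambda_j}$. The inclusion $\iota_{\vec\lambda}$ of this summand is the crossingless skein with one strand of color $V_{\lambda_j}$ through the $j$-th band and with all $4g$ ends on the gate.

\item[(A2)] Boundary connected sum corresponds to the braided tensor product of algebras. In particular $A_g=A_1\,\tilde\otimes\,A_{g-1}$ and $A_0=\kk$.

\item[(A3)] The algebra $A_1=\mathcal D_q(G)$ is generated by two copies of $\OO$, carried by $a_1$ and $b_1$. Their matrices $\sA=\sA_X$ and $\sB=\sB_V$ satisfy
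\begin{equation}\label{cross}
R_{21}\sA_{13}R_{12}\sB_{23}=\sB_{23}R_{21}\sA_{13}R_{21}^{-1}\quad\text{in }\End(X)\otimes\End(V)\otimes A_1 .
\end{equation}
\end{enumerate}

We name the two loops of each handle so that \eqref{cross} holds. From now on $\OO\subset A_g$ means the copy carried by $a_1$.

Let $(A_g)_{\le n}$ be the sum of the $A(\vec\lambda)$ with all $|\lambda_j|\le n$. Its dimension is $(\dim\OO_{\le n})^{2g}$. This is an algebra filtration, because $V_\nu\subset V_\lambda\otimes V_\mu$ implies $|\nu|\le|\lambda|+|\mu|$. Each dominant $\lambda$ is a sum of at most $C|\lambda|$ members of a fixed finite set of dominant weights, so $(A_g)_{\le n}\subset((A_g)_{\le C})^{Cn}$. Thus the filtration can be used to compute Gelfand--Kirillov dimensions.

An \emph{$A_g$-module} will always mean a left module in $\CC$. Its submodules and the terms of its filtrations are required to be $U$-stable.

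\begin{lem}\label{translation}
Let $g\ge1$, let $L$ be a filtered $A_g$-module, and let the highest weights of $V\in\CA$ have norm at most $m$. There is an isomorphism of $\OO$-modules
\[
\theta:V^{\mathrm{triv}}\otimes L\longrightarrow V\otimes L,\qquad \theta(V\otimes L_{\le n})\subset V\otimes L_{\le n+m}.
\]
Here $\OO$ acts on the source through $L$ alone, and on the target through $\Delta:\OO\to U\otimes\OO$.
\end{lem}
\begin{proof}
We compute on $X\otimes V\otimes L$. The matrix $\sA_X$ acts by $\sA_{13}$ for the first structure. By \eqref{coproduct}, it acts by $R_{21}\sA_{13}R_{12}$ for the second. Since $\sA_{13}$ is $U$-linear on $X\otimes L$, it commutes with $R_{23}R_{21}$. Thus $R_{21}\sA_{13}R_{21}^{-1}=R_{23}^{-1}\sA_{13}R_{23}$, and \eqref{cross} becomes
\[
(R_{21}\sA_{13}R_{12})(\sB_{23}R_{23}^{-1})=(\sB_{23}R_{23}^{-1})\sA_{13}.
\]
Take $\theta=\sB_VR^{-1}$. The operator $R^{-1}$ preserves $V\otimes L_{\le n}$, and the entries of $\sB_V$ lie in $(A_g)_{\le m}$.
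\end{proof}

\subsection{Attaching handles}

If $\partial M$ is a closed connected surface of genus $g$, then $V\mapsto\SSk(M,V)$, with $V$ placed at the gate, defines a complex $\SSk^\Int(M)$ of $A_g$-modules. We use the following parts of \cite[\S3]{Bai}.

\begin{enumerate}
\item[(B1)] $\rmH_0\SSk(M,X)=\Sk(M,X)$ for each boundary labeling $X$, and a ball has no higher homology.
\item[(B2)] Gluing along a surface $\Sigma$ induces an equivalence from the derived tensor product over $\SSkcat(\Sigma)$ to the derived skein module of the union. As in \cite{Bai}, this is an equivalence of modules for the remaining boundary.
\item[(B3)] For a punctured surface, modules over the derived skein category are complexes of modules over the ordinary internal skein algebra. For a handlebody, $\SSk^\Int(H)\simeq\Sk^\Int(H)$.
\end{enumerate}

For an $A_g$-module $L$ with $g\ge1$, let $B(L)$ be the bar complex with terms $\OO^{\otimes i}\otimes L$. It computes $\Tor^\OO_\bullet(\kk,L)$. The algebra $A_{g-1}$ acts on it by braiding past $\OO^{\otimes i}$ and then acting on $L$. This action commutes with the face maps, by (A2) and the naturality of the braiding. We extend $B$ to nonnegative complexes by totalization. It is exact and preserves quasi-isomorphisms.

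\begin{lem}\label{handle}
Let $\partial M$ be connected of genus $g\ge1$, and let $M'$ be obtained by attaching a 2-handle along $a_1$. As modules over $A_{g-1}$,
\[
\SSk^\Int(M')\simeq B(\SSk^\Int(M)),\qquad \Sk^\Int(M')\cong\kk\otimes_\OO\Sk^\Int(M).
\]
\end{lem}
\begin{proof}
The argument is that of \cite[Proposition 4.1]{Bai}, applied to the attaching annulus. Take this annulus to consist of the band $a_1$ and the adjacent part of the disk, disjoint from $\Sigma_{g-1}^\circ$. Its internal skein algebra is $\OO$. Place a label $V$ at the gate of $\Sigma_{g-1}^\circ$. By (B2), $\SSk(M',V)$ is the derived tensor product, over the skein category of the annulus, of the module of the handle with $\SSk(M,-\cup V)$.

By (B1) and (B3), the handle gives the right $\OO$-module $\kk$. Replace it by its bar resolution, with terms $\OO^{\otimes i}\otimes\OO$. A free module $X\otimes\OO$ with $X\in\CA$ is a representable functor. By the Yoneda lemma it contributes
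\[
\SSk(M,X^*\otimes V)=\Hom(V,X\otimes\SSk^\Int(M)).
\]
So the tensor product is $\Hom(V,B(\SSk^\Int(M)))$. Skeins in $\Sigma_{g-1}^\circ$ miss the annulus, so they act by braiding past $X$.

The second formula follows in the same way from the gluing theorem for ordinary skein modules \cite[Theorem 2.5]{GJS}. See also \cite[\S4]{JR}.
\end{proof}

Let $M$ be compact, connected and oriented, with connected nonempty boundary of genus $h$. It is obtained from a handlebody $H$ of some genus $g$ by attaching $g-h$ two-handles. The attaching curves have connected complement. So we may choose the bands on $\Sigma_g^\circ\subset\partial H$ in such a way that these curves are $a_1,\dots,a_{g-h}$.

\begin{defn}\label{presentation}
Choose $g$ disjoint meridian disks that miss the gate and cut $H$ into a ball. The \emph{complexity} of this presentation of $M$ is the least $\ell\ge1$ such that each disk meets the union of the $2g$ based loops $a_j,b_j$ in at most $\ell$ points, all transverse. Put
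\[
K(M)=B^{g-h}(\Sk^\Int(H)),
\]
a complex of $A_h$-modules. We regard a Heegaard splitting of a closed manifold as a presentation of the complement of a ball.
\end{defn}

By Lemma \ref{handle}, $\rmH_0K(M)=\Sk^\Int(M)$, and $K(M)\simeq\SSk^\Int(M)$ in every derived skein theory.

\section{Holonomic modules}\label{holonomic}

\begin{defn}
An $A_g$-module $L$ has \emph{minimal growth}, with constant $e$, if it has a filtration with $\dim L_{\le n}\le e\,n^{gD}$ for all $n\ge1$. It is \emph{holonomic} if it is a finite iterated extension of modules of minimal growth.
\end{defn}

Minimal growth passes to submodules and quotients. Hence holonomic modules are closed under submodules, quotients and extensions. Finite generation is not part of the definition.

\subsection{The Bernstein inequality}

In this subsection we write $A=A_g$.

\begin{lem}\label{simple}
If $Y\subset A_{\le n}$ is a nonzero $U$-submodule, then $1\in A_{\le Cn}\,Y\,A_{\le Cn}$.
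\end{lem}
\begin{proof}
Let $\pi:A\to A(\vec0)=\kk$ be the projection given by (A1).

\emph{Step 1: the pairing $(y,x)\mapsto\pi(yx)$ is nondegenerate on $A_{\le n}$.} Stack $\iota_{\vec\mu}$ on $\iota_{\vec\lambda}$. Applying $\pi$ inserts in the $j$-th band the projection of $V_{\mu_j}\otimes V_{\lambda_j}$ onto its invariants. The result is zero unless $V_{\mu_j}\cong V_{\lambda_j}^*$ for all $j$. In that case $|\mu_j|=|\lambda_j|$, and each projection is a nonzero multiple of a cap followed by a cup. Retract these out of the bands. We obtain $4g$ arcs in disjoint vertical strips, each joining an end of the lower skein to the end above it. Up to twists, this tangle is the evaluation pairing between the two layers, which is nondegenerate.

It follows that $Y'=A_{\le n}Y$ is a $U$-submodule of $A_{\le2n}$ with $\pi(Y')=\kk$.

\emph{Step 2: on $A_{\le2n}$, the map $\pi$ is given by meridians of small color.} Let $\gamma_j$ be the cocore of the $j$-th band. Let $m_{j,\nu}:A\to A$ add the loop $\partial(\gamma_j\times I)$, colored by $V_\nu$. By the Hopf link formula, for a suitable orientation of the loop, $m_{j,\nu}$ acts on $A(\vec\lambda)$ by the scalar $\mathrm{ch}V_\nu(t_{\lambda_j})$, where
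\[
t_\lambda\in\Hom(\Lambda,\kk^\times),\qquad t_\lambda(\eta)=q^{2(\eta,\lambda+\rho)}.
\]
(Another choice of ribbon element changes $m_{j,\nu}$ only by a sign.)

Consider the points $wt_\lambda$ with $w\in W$, $\lambda\in\Lambda^+$ and $|\lambda|\le2n$. They are pairwise distinct, because $\lambda+\rho$ is regular and $q$ is not a root of unity. Each of the $r$ coordinates $e^{\eta_l}$ takes at most $Cn$ values on them. Lagrange interpolation in each coordinate gives a polynomial $p$ of degree at most $Cn$ that equals $1$ at $t_0$ and vanishes at all the other points.

The function $\sum_ww(p)$ equals $1$ at $t_0$ and vanishes at the other $t_\lambda$. Being invariant, it has the form $\sum_{|\nu|\le Cn}c_\nu\,\mathrm{ch}V_\nu$. Put $\Omega_j=\sum_\nu c_\nu m_{j,\nu}$. Then
\[
\pi=\Omega_1\cdots\Omega_{2g}\quad\text{on }A_{\le2n}.
\]

\emph{Step 3: a meridian is a two-sided multiplication.} We claim that for every $U$-submodule $Y''\subset A$ and every $|\nu|\le k$,
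\begin{equation}\label{twosided}
m_{j,\nu}(Y'')\subset A_{\le Ck}\,Y''\,A_{\le Ck}.
\end{equation}
Represent a morphism $x:V\to Y''$ by a skein in the middle third of $\Sigma_g^\circ\times I$ that approaches $\partial\Sigma_g^\circ\times I$ only at the gate. The meridian consists of an arc above $x$, an arc below $x$, and two vertical segments near $\partial\Sigma_g^\circ\times I$.

Since $\partial\Sigma_g^\circ$ is connected, we can slide the vertical segments along it into a collar of the wall $J\times I$, without meeting $x$. This drags the upper and lower arcs into two copies of an arc with ends on the gate. That arc does not depend on $x$ or $\nu$, so it runs through each band at most $C$ times. Colored by $V_\nu$, the two copies are therefore morphisms $x_\pm:V_\pm\to A_{\le Ck}$. The tangle in the collar is a morphism $\varphi:V\to V_+\otimes V\otimes V_-$. Hence
\[
m_{j,\nu}\circ x=\mathrm{mult}\circ(x_+\otimes x\otimes x_-)\circ\varphi,
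\]
which proves \eqref{twosided}.

By Steps 1 and 2, $1\in\Omega_1\cdots\Omega_{2g}(Y')$. Applying \eqref{twosided} $2g$ times proves the lemma.
\end{proof}

\begin{thm}\label{bernstein}
Let $L$ be an $A_g$-module.
\begin{enumerate}
\item If $L$ is filtered and $L_{\le0}\ne0$, then $\dim L_{\le Cn}\ge C^{-1}n^{gD}$. In particular, every nonzero $A_g$-module has Gelfand--Kirillov dimension at least $gD$.
\item If $L$ has minimal growth with constant $e$, then its length is at most $Ce$. If moreover $L\neq0$, its Gelfand--Kirillov dimension is $gD$.
\end{enumerate}
In particular, holonomic modules have finite length and are finitely generated.
\end{thm}
\begin{proof}
(1) Let $c$ be the constant of Lemma \ref{simple}. The space $Y=\{x\in A_{\le n}:xL_{\le cn}=0\}$ is a $U$-submodule, since $L_{\le cn}$ is one. If $Y\ne0$, then
\[
L_{\le0}\subset A_{\le cn}YA_{\le cn}L_{\le0}=0,
\]
a contradiction. So $A_{\le n}$ embeds in $\Hom_\kk(L_{\le cn},L_{\le(c+1)n})$. This gives $\dim L_{\le(c+1)n}\ge(\dim\OO_{\le n})^g$, and we apply \eqref{dimO}. For the second assertion, use the filtration $A_{\le n}L_0$ of $AL_0$, where $L_0\ne0$ is a finite-dimensional $U$-submodule.

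(2) Take a strictly increasing chain of submodules with $k$ steps, and give the $k$ subquotients their induced filtrations. For some $n_0$, all of them are nonzero in filtration degree $n_0$. Apply (1) to the shifted filtrations and add:
\[
k\,C^{-1}n^{gD}\le\dim L_{\le Cn+n_0}\le e\,(Cn+n_0)^{gD}.
\]
Letting $n\to\infty$ gives $k\le C^{gD+1}e$. Any finite-dimensional $L_0\subset L$ lies in some $L_{\le n_1}$, and then $A_{\le n}L_0\subset L_{\le n+n_1}$. So the Gelfand--Kirillov dimension is at most $gD$.
\end{proof}

\subsection{Growth of derived coinvariants}

Let $g\ge1$ and let $L$ be a filtered $A_g$-module. Let $\Tor_i^\OO(\kk,L)_{\le n}$ consist of the classes of cycles in $(\OO_{\le n})^{\otimes i}\otimes L_{\le n}$. The braiding preserves $U$-submodules, so this is a filtration of $\Tor_i^\OO(\kk,L)$ as an $A_{g-1}$-module.

\begin{thm}\label{drop}
We have $\Tor_i^\OO(\kk,L)=0$ for $i>D$. For all $i$,
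\[
n^D\,\dim\Tor_i^\OO(\kk,L)_{\le n}\le C\dim L_{\le Cn}.
\]
In particular, if $L$ has minimal growth with constant $e$, then each $\Tor_i^\OO(\kk,L)$ has minimal growth over $A_{g-1}$ with constant $Ce$.
\end{thm}
\begin{proof}
Turn left $U$-modules into right modules by $v\cdot u=S^{-1}(u)v$. The antipode identifies the resulting module $U$ with the right regular module, and changes degrees by a bounded factor. So Proposition \ref{test} holds for the right modules $T_n$ and $\kk$. Projective right $U$-modules are flat over $\OO$ by Lemma \ref{flat}, and the vanishing follows. We may now assume $i\le D$.

\emph{Step 1: moving $T_n$ to the other side.} Let $P_{n,i}=T_n\otimes\OO^{\otimes i}\otimes\OO$ be the bar resolution of the right $\OO$-module $T_n$. Define $\Psi:B(T_n\otimes L)\to P_n\otimes_\OO L$ by
\[
\Psi\big([x^1|\cdots|x^i]\,(v\otimes y)\big)=x^1_{(1)}\cdots x^i_{(1)}v\otimes[x^1_{(2)}|\cdots|x^i_{(2)}]\,y .
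\]
This is well defined by \eqref{coproduct}. It commutes with the first face map because $S^{-1}(x_{(2)})x_{(1)}=\varepsilon(x)$, and with the others because $\Delta$ is multiplicative. It is an isomorphism: the inverse is given by the same formula with $S^{-1}(x^1_{(1)}\cdots x^i_{(1)})$ acting on $v$. By \eqref{coproduct}, it does not raise the degree of any factor $\OO$ or $L$.

\emph{Step 2: comparing resolutions.} We construct chain maps of right $\OO$-modules $\phi_n:P_n\to Q_n$ lifting the identity of $T_n$, such that for all $i$ and $c$ there is $c'$ with
\begin{equation}\label{control}
\phi_n\big(T_n\otimes(\OO_{\le cn})^{\otimes i}\otimes1\big)\subset(Q_{n,i})_{\le c'n}\qquad\text{for all }n.
\end{equation}
Choose a basis of $T_n$ and a basis of $\OO$ adapted to its filtration. These give an $\OO$-basis of $P_{n,i}$. Proceed by induction on $i$, sending a basis element $\beta$ to a preimage of least degree of the cycle $\phi_n(\partial\beta)$.

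For $i=0$, Proposition \ref{test}(3) gives \eqref{control} directly. Let $i>0$, and suppose $\beta\in T_n\otimes(\OO_{\le cn})^{\otimes i}\otimes1$. Then
\[
\partial\beta\in\big(T_n\otimes(\OO_{\le2cn})^{\otimes(i-1)}\otimes1\big)\cdot\OO_{\le cn}.
\]
By the induction hypothesis and \eqref{OinU}, the degree of $\phi_n(\partial\beta)$ is at most $c''n$, with $c''$ independent of $n$ and $\beta$. Proposition \ref{test}(3) now gives \eqref{control}.

\emph{Step 3: counting.} Both $P_n$ and $Q_n$ are flat resolutions of $T_n$ over $\OO$. With $\theta$ from Lemma \ref{translation}, the composite
\[
T_n\otimes B(L)=B(T_n^{\mathrm{triv}}\otimes L)\xrightarrow{\ \theta\ }B(T_n\otimes L)\xrightarrow{\ \Psi\ }P_n\otimes_\OO L\xrightarrow{\ \phi_n\ }Q_n\otimes_\OO L
\]
is therefore a quasi-isomorphism.

Choose a space $Z$ of cycles in $(\OO_{\le n})^{\otimes i}\otimes L_{\le n}$ that maps isomorphically onto $\Tor_i^\OO(\kk,L)_{\le n}$. The composite is injective on $T_n\otimes Z$, because it is injective on homology. By Lemma \ref{translation}, Proposition \ref{test}(1) and \eqref{control}, it sends $T_n\otimes Z$ into the image of $(U_{\le Cn}\otimes L_{\le Cn})^{b_i}$ in $(U\otimes_\OO L)^{b_i}$. Lemma \ref{flat} gives
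\[
n^D\dim Z\le\dim T_n\cdot\dim Z\le 2^rb_i\dim L_{\le Cn}.\qedhere
\]
\end{proof}

\section{Finiteness properties}\label{finiteness}

\subsection{Manifolds with boundary}

\begin{lem}\label{handlebody}
In the setting of Definition \ref{presentation}, the $A_g$-module $\Sk^\Int(H)$ has minimal growth with constant $C\ell^{gD}$.
\end{lem}
\begin{proof}
Every skein in $H$ can be pushed into a collar of $\Sigma_g^\circ$. So the subspaces $(A_g)_{\le n}\cdot\emptyset$ form a filtration. If all $|\lambda_j|\le n$, the skein $\iota_{\vec\lambda}$ crosses each meridian disk in at most $\ell$ strands. Their tensor product has highest weights of norm at most $\ell n$.

Decompose these tensor products into simple modules, and evaluate the rest of the skein in the complementary ball. This shows that $(A_g)_{\le n}\cdot\emptyset$ lies in the image of the fixed morphism
\[
\bigoplus_{|\mu_1|,\dots,|\mu_g|\le\ell n}\ \bigotimes_{j=1}^gV_{\mu_j}^*\otimes V_{\mu_j}\longrightarrow\Sk^\Int(H)
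\]
given by one strand through each disk. The source has dimension $(\dim\OO_{\le\ell n})^g\le C(\ell n)^{gD}$.
\end{proof}

\begin{thm}\label{main}
Let $M$ be compact, connected and oriented, with connected boundary of genus $h$ and a presentation of genus $g$ and complexity $\ell$. The homology groups of $K(M)\simeq\SSk^\Int(M)$ are holonomic $A_h$-modules. They vanish above degree $(g-h)D$, and the sum of their lengths is at most $C\ell^{gD}$. The module $\rmH_0K(M)=\Sk^\Int(M)$ has minimal growth.
\end{thm}
\begin{proof}
We prove the following by induction on $p$, for all $g\ge p$. If $L$ is an $A_g$-module of minimal growth with constant $e$, then the homology of $B^p(L)$ is holonomic, lies in degrees at most $pD$, has total length at most $Ce$, and has minimal growth in degree zero.

The case $p=0$ is Theorem \ref{bernstein}. Let $p>0$ and put $L_j=\Tor_j^\OO(\kk,L)$. By Theorem \ref{drop}, each $L_j$ has minimal growth with constant $Ce$, and $L_j=0$ for $j>D$. The truncations of $B(L)$ exhibit it as an iterated extension of the complexes $L_j[j]$. Hence $B^p(L)$ is an iterated extension of the complexes $B^{p-1}(L_j)[j]$, $0\le j\le D$. Moreover $\rmH_0B^p(L)=\rmH_0B^{p-1}(L_0)$. The induction hypothesis and the long exact sequences give the claim.

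Now take $p=g-h$ and apply Lemma \ref{handlebody}.
\end{proof}

For any $M$, the functor $\mathcal H_i(M):X\mapsto\rmH_i\SSk(M,X)$ is a module over the ordinary skein category $\Skcat(\partial M)$. For $i=0$ it is the ordinary relative skein module.

\begin{thm}\label{boundary}
Let $M$ be compact, connected and oriented, with boundary components of genera $h_1,\dots,h_m$, where $m\ge1$. Put $h=\sum_jh_j$.
\begin{enumerate}
\item Each $\mathcal H_i(M)$ has finite length over $\Skcat(\partial M)$, and $\mathcal H_i(M)=0$ for large $i$.
\item Each $\rmH_i\SSk(M)$ has finite length over $\Skalg(\partial M)$. In particular it is finitely generated.
\item The internal skein module of $M$, with one gate on each boundary component, is finitely generated over $A_{h_1}\otimes\cdots\otimes A_{h_m}$. It is zero or has Gelfand--Kirillov dimension $hD$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) Form $M^+$ by gluing a ball to $M$ along $m$ disks, one in each boundary component. Then $\partial M^+$ is connected of genus $h$, and we put its gate on the ball. Since $\CA$ is semisimple, (B1) and (B2) give
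\begin{equation}\label{plus}
\rmH_i\SSk^\Int(M^+)=\bigoplus_{\lambda_1,\dots,\lambda_m}(V_{\lambda_1}\otimes\cdots\otimes V_{\lambda_m})\otimes\mathcal H_i(M)(V_{\lambda_1},\dots,V_{\lambda_m}).
\end{equation}
For $i=0$ this is the ordinary gluing theorem.

Let $\mathcal L\subset\mathcal H_i(M)$ be a submodule. Substituting $\mathcal L$ in \eqref{plus} gives a subobject $\mathcal L^+$. By (A2), $A_h$ is generated by skeins that are each carried by a single component of $\partial M$. Such a skein can be pushed through the corresponding gluing disk. It then acts by a morphism of $\Skcat(\partial M)$ together with a tangle in the ball. So $\mathcal L^+$ is an $A_h$-submodule.

Every object of $\Skcat(\partial M)$ is isomorphic to one supported in the $m$ disks. Hence $\mathcal L\mapsto\mathcal L^+$ preserves strict inclusions. Now (1) follows from Theorem \ref{main} for $M^+$.

(2) Let $Y$ be a submodule of $\mathcal H_i(M)(\emptyset)$ over $\End(\emptyset)=\Skalg(\partial M)$. The subfunctor generated by $Y$ takes the value $Y$ at $\emptyset$. So (1) implies (2).

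(3) The module in question is the right side of \eqref{plus} for $i=0$, regarded as a $U^{\otimes m}$-module. The actions of $A_h$ and of $\bigotimes_jA_{h_j}$ on it differ only by braidings. For a finite-dimensional $U^{\otimes m}$-submodule $Y$ we therefore have
\[
(A_h)_{\le n}\,Y=\Big(\bigotimes_j(A_{h_j})_{\le n}\Big)Y .
\]
Both assertions now follow from Theorems \ref{main} and \ref{bernstein} for $M^+$.
\end{proof}

\subsection{Closed manifolds}

Recall that $\rmH_\bullet(G)$ is an exterior algebra on generators of degrees $2d_1-1,\dots,2d_r-1$. For closed connected $M$ and $q$ not a root of unity, Bai's formula \cite[Theorems 4.2 and 4.4]{Bai} reads
\begin{equation}\label{baiformula}
\SSk(M)\simeq\SSk^\Int(M-\mathbb B)\otimes^{\mathbb L}_{\rmH_\bullet(G)}\kk .
\end{equation}

\begin{thm}\label{closed}
Let $M$ be closed, connected and oriented, with a Heegaard splitting of genus $g$ and complexity $\ell$.
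\begin{enumerate}
\item The homology of $K(M-\mathbb B)\simeq\SSk^\Int(M-\mathbb B)$ lies in degrees $0,\dots,gD$ and has total dimension at most $C\ell^{gD}$. In particular $\dim\Sk(M)\le C\ell^{gD}$.
\item Each $\rmH_i\SSk(M)$ is finite-dimensional, and there is $f_M\in\mathbb Z[t]$ with
\[
\sum_{i\ge0}\dim\rmH_i\SSk(M)\,t^i=\frac{f_M(t)}{\prod_{j=1}^r(1-t^{2d_j})}.
\]
\end{enumerate}
\end{thm}
\begin{proof}
(1) This is Theorem \ref{main} with $h=0$. An $A_0$-module of minimal growth with constant $e$ has dimension at most $e$. So the induction in that proof bounds the total dimension as well as the total length. Every skein in $M$ can be moved off $\mathbb B$, which gives the last assertion.

(2) Put $\mathsf E=\rmH_\bullet(G)$ and $K=\SSk^\Int(M-\mathbb B)$. By \eqref{baiformula}, the graded dual of $\rmH_\bullet\SSk(M)$ is $\Ext_{\mathsf E}(K,\kk)$. This is a graded module over the Noetherian ring
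\[
\Ext_{\mathsf E}(\kk,\kk)=\kk[y_1,\dots,y_r],\qquad\deg y_j=2d_j .
\]
The algebra $\mathsf E$ is nonnegatively graded with $\mathsf E_0=\kk$. So by (1), the truncations of $K$ exhibit it as a finite iterated extension of shifts of $\kk$. The long exact sequences show that $\Ext_{\mathsf E}(K,\kk)$ is finitely generated. The Hilbert--Serre theorem gives the formula.
\end{proof}

\subsection{Compact generation of skein categories}

\begin{thm}\label{generator}
Let $\Sigma$ be a closed connected oriented surface. Let $X_n\in\Skcat(\Sigma)$ be a single point labeled by $\bigoplus_{|\lambda|\le n}V_\lambda$.
\begin{enumerate}
\item Strict chains of two-sided ideals of $\Skcat(\Sigma)$ have bounded length. The same holds for $\Skalg(\Sigma)$.
\item For large $n$, the object $X_n$ is a compact projective generator of the category of $\Skcat(\Sigma)$-modules.
\item For large $n$, the object $X_n$ is a compact generator of the free cocompletion $\widehat{\SSkcat(\Sigma)}$.
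\end{enumerate}
\end{thm}
\begin{proof}
The module $\mathcal H_0(\Sigma\times I)$ is the Hom bifunctor of $\Skcat(\Sigma)$, and its submodules are the two-sided ideals. So (1) follows from parts (1) and (2) of Theorem \ref{boundary}.

Let $\mathcal I_n$ be the ideal generated by $\id_{X_n}$. These ideals increase with $n$. Every object is isomorphic to a single point with a label in $\CA$, so its identity lies in some $\mathcal I_n$. By (1) the chain stabilizes. Hence one ideal $\mathcal I_n$ contains every identity morphism.

For each object $X$ we can then write $\id_X=\sum_{j=1}^ku_jv_j$ with $v_j:X\to X_n$ and $u_j:X_n\to X$. So the module represented by $X$ is a retract of a finite sum of copies of the module represented by $X_n$. Representable modules are compact projective and together they generate. This proves (2).

By (B1), $\rmH_0\SSkcat(\Sigma)=\Skcat(\Sigma)$. So the same retractions exist in the homotopy category of $\widehat{\SSkcat(\Sigma)}$. The representable objects are compact and generate this category, which proves (3).
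\end{proof}

\begin{rem}
By Theorem \ref{generator}(2), there is a finite set of colors, depending only on $G$, $q$ and the genus of $\Sigma$, with the following property. Whenever $\Sigma$ is embedded in an oriented 3-manifold $M$, the space $\Sk(M)$ is spanned by ribbon graphs that cross $\Sigma$ at most once, in a color from that set.
\end{rem}

\end{document}
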